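# Spatial coagulation at positive density: gelation threshold, coarsening and Stockmayer's solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spatial Marcus–Lushnikov process in the *thermodynamic limit*: the atoms have density one on a $d$-dimensional torus of diverging volume, and the coagulation kernel is not rescaled. For kernels of degree $\lambda$ in the masses that decay like $|x-x'|^{-s}$, $s>d$, we prove that *gelation occurs if and only if $s<\lambda d$*, under a condition on the placement of merged particles. Below this threshold the gel is a single macroscopic particle. Above it we find the growth exponent of the masses. For the product kernel we then let the interaction range diverge. After gelation the limit is *Stockmayer's solution*, and not the Flory solution of the mean-field process. Finally, we prove the $t^{1/3}$ coarsening law for Smoluchowski's coalescing Brownian droplets at a fixed small volume fraction. The main tool is a *transport inequality* that needs no information on correlations.

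## 1. Introduction

A system of coagulating particles gels if a positive fraction of its mass reaches infinite size in finite time. Andreis, König, Langhammer and Patterson [2] study this transition for particles with locations. They use mean-field scaling, in which each particle interacts weakly with a diverging number of others, and they name the thermodynamic limit as a further direction. This paper determines when the transition survives in that limit. Section 1.1 summarises the results, Section 1.2 defines the model, and Section 1.3 defines gelation.

### 1.1. Summary of the results

**The setting.** Particles have a location and an integer mass. They merge in pairs at a rate of degree $\lambda$ in the masses that decays with power $s$ of the distance. The density is fixed, the volume diverges, and all times are considered.

**The question.** Mean-field theory predicts gelation whenever $\lambda>1$. At fixed density, however, a large particle depletes its neighbourhood, and its possible partners are far away. The model has no obvious monotonicity and no closed kinetic equation.

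**The contributions.**

1. Gelation occurs exactly when $s<\lambda d$. For the product kernel the condition is $s<2d$. Short-range kernels of polynomial growth never gel.
2. For $s>\lambda d>d$, the typical mass grows like $t^{d/(s-\lambda d)}$.
3. For the product kernel with range $R\to\infty$, the mass distribution converges at all times to Stockmayer's solution. The gelation time converges to its mean-field value if $s<2d$, and is infinite for every $R$ otherwise.
4. Brownian droplets at a fixed small volume fraction do not gel, and they coarsen at the rate predicted by Smoluchowski's theory.

**A transport inequality.** To form a particle of mass $m$, atoms must travel a distance of order $m^{1/d}$. We construct a functional of the displacements that dominates a moment of the masses. It does not increase in mean under coagulations at distances much smaller than $m^{1/d}$, however fast these are. The remaining coagulations are controlled by a deterministic packing bound.

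**The Gibbs representation.** The representation of [2] by interacting coagulation trajectories remains valid at fixed density. We combine it with Jensen's inequality and a particle count to identify the limit in (3) after gelation.

### 1.2. The spatial Marcus–Lushnikov process at positive density

Let $\mathbb T_n=(\mathbb R/n\mathbb Z)^d$ with $d,n\ge1$, and write $|x-x'|$ for its distance. At time zero there are particles of mass one, called *atoms*, at the points of a Poisson process of intensity one.

Two particles $(x,m)$ and $(x',m')$ are replaced by one of mass $m+m'$ at rate $K((x,m),(x',m'))$. The kernel $K$ is symmetric and translation invariant, and may depend on $n$. The new particle is placed by one of the two rules of [2, Remark 1.1]:

- the *centre-of-mass rule*: at the centre of mass of the pair, on a shortest segment joining them;
- the *lottery rule*: at $x$ with probability $m/(m+m')$, and at $x'$ otherwise.

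We write $\Xi_t$ for the configuration at time $t$ and $(x_i,m_i)$ for its particles.

Fix $s>d$ and $\lambda\ge0$, and put
$$\sigma=\frac sd-\lambda .$$
We use the following conditions, with $h,H\in(0,\infty)$ independent of $n$:
$$K((x,m),(x',m'))\le H\,(m\vee m')^\lambda\,(1+|x-x'|)^{-s},\tag{1.1}$$
$$K((x,m),(x',m'))\ge h\,(m\wedge m')^\lambda\,(1+|x-x'|)^{-s},\tag{1.2}$$
$$\text{the lottery rule is used, or the centre-of-mass rule is used and } s>d+1.\tag{1.3}$$
Both bounds hold for $(m^\alpha m'^{\alpha'}+m^{\alpha'}m'^\alpha)(1+|x-x'|)^{-s}$ with $\alpha,\alpha'\ge0$ and $\alpha+\alpha'=\lambda$.

### 1.3. The typical mass and the gelation time

The law of the mass of the particle containing a typical atom is given by
$$\langle f(m)\rangle_t=n^{-d}\,\mathbb E\sum_{i}m_i(t)f(m_i(t)).$$
We write $\langle m\le L\rangle_t$ when $f$ is the indicator of $\{m\le L\}$, and similarly for other sets. As in [2, Section 2.3], the non-gel mass and the gelation time are
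$$\mathrm{NG}_t=\lim_{L\to\infty}\limsup_{n\to\infty}\langle m\le L\rangle_t,\qquad T_{\rm gel}=\inf\{t:\mathrm{NG}_t<1\}.$$
Both $\langle m\le L\rangle_t$ and $\mathrm{NG}_t$ are non-increasing in $t$.

Constants $c,C$ may change from line to line and never depend on $n$. The volume of the unit ball is $\omega_d$.

Section 2 states the results, and Section 3 discusses them and the literature. Section 4 develops the tools. Sections 5–7 complete the proofs.

## 2. Results

### 2.1. First main result: the gelation threshold

Let $M_t$ be the largest mass at time $t$. Let $G^L_t$ be the total mass of all particles of mass $>L$ other than the largest.

**Theorem 2.1 (Criteria for non-gelation and for gelation).**

1. *No gelation. Assume (1.1), (1.3) and $s\ge\lambda d$. Then $T_{\rm gel}=\infty$. More precisely, $\sup_n\langle m^p\rangle_t\le Ce^{Ct}$ for each $p\in(0,s/d-1)$.*

2. *Gelation. Assume (1.2) and $s<\lambda d$. Then $T_{\rm gel}<\infty$ and $\mathrm{NG}_t\le Ct^{-d/s}$. The gel is one particle, in the sense that for every $T$*
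$$\lim_{L\to\infty}\limsup_{n\to\infty}\int_0^Tn^{-d}\,\mathbb EG^L_t\,dt=0.\tag{2.1}$$
*Moreover, $\liminf_n n^{-d}\,\mathbb EM_t=1-\mathrm{NG}_t$ at every continuity point $t>0$ of $\mathrm{NG}$.*

3. *Positive gelation time. Assume that $K\le mm'\psi(x-x')$ with $\int_{\mathbb T_n}\psi\le H_0$ for all $n$. Then $T_{\rm gel}\ge1/(eH_0)$. Under the lottery rule, $T_{\rm gel}\ge1/H_0$.*

The proof is in Section 5. For the main example of [2], the theorem gives a complete answer.

**Corollary 2.2 (Product kernels).** *Let $K$ lie between two positive multiples of $mm'(1+|x-x'|)^{-s}$. Use the lottery rule in any dimension, or the centre-of-mass rule in $d\ge2$. Then $0<T_{\rm gel}<\infty$ if $s<2d$, and $T_{\rm gel}=\infty$ if $s\ge2d$.*

### 2.2. Second main result: the growth of the masses

When space suppresses the gelation predicted by mean-field theory, the system coarsens at a definite rate.

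**Theorem 2.3 (Coarsening law).** *Assume (1.1)–(1.3), $\lambda>1$ and $s>\lambda d$. Then for all $t,A\ge1$,*
$$\limsup_{n\to\infty}\big\langle m\notin[A^{-1}t^{1/\sigma},At^{1/\sigma}]\big\rangle_t\le CA^{-c}.$$

The proof is in Section 5.

### 2.3. Third main result: the Kac limit

Let $\varphi:\mathbb R^d\to(0,\infty)$ be continuous, even and positive definite, with $\int\varphi=1$ and $\varphi(x)\le H(1+|x|)^{-s}$. Examples are Gaussians and the normalised version of $(1+|x|^2)^{-s/2}$. For $1\le R\le n$ take
$$K=mm'\varphi_R(x-x'),\qquad\varphi_R(x)=\sum_{z\in\mathbb Z^d}R^{-d}\varphi\big((x+nz)/R\big).\tag{2.2}$$
In units of length $R$, this is the model of [2] with $N=R^d$ atoms per unit volume, on a torus of side $n/R$.

Let $Z_k(t)$ be the number of particles of mass $k$. Stockmayer's solution of the Smoluchowski equation is
$$c_k(t)=\frac{k^{k-2}}{k!}\,t^{k-1}e^{-kt}\quad(t\le1),\qquad c_k(t)=\frac{k^{k-2}}{k!}\,\frac{e^{-k}}t\quad(t\ge1).$$
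Its mass is $\sum_kkc_k(t)=\min(1,1/t)$.

**Theorem 2.4 (Convergence to Stockmayer's solution).** *Take the kernel (2.2) and the lottery rule.*

1. *If $R\to\infty$ and $n/R\to\infty$, then $n^{-d}Z_k(t)\to c_k(t)$ in $L^2$, for all $k\ge1$ and $t\ge0$.*

2. *Let $\mathrm{NG}^R$ and $T^R_{\rm gel}$ refer to the limit $n\to\infty$ at fixed $R$. If $s\ge2d$, then $T^R_{\rm gel}=\infty$ for every $R$. If $s<2d$ and $\varphi(x)\ge h(1+|x|)^{-s}$, then $T^R_{\rm gel}\ge1$ and*
$$\lim_{R\to\infty}T^R_{\rm gel}=1,\qquad\lim_{R\to\infty}\mathrm{NG}^R_t=\min(1,1/t).$$

The proof is in Section 6.

The mean-field process without space converges instead to Flory's solution, which is the first formula for $c_k(t)$ continued to $t>1$; see [1]. There the non-gel mass decays exponentially in $t$, and $c_k(t)$ decays exponentially in $k$ for $t>1$. In Theorem 2.4 the critical tail $k^{-5/2}$ persists at all times $t\ge1$.

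### 2.4. Fourth main result: Brownian droplets

The method also applies to moving particles. Keep the initial condition, and let a particle of mass $m$ be a ball of radius $\varepsilon m^{1/d}$. The centres perform independent Brownian motions with generators $m^{-\gamma}\Delta$.

Two balls that touch merge at once at their centre of mass. Overlaps, including those at time zero, are removed instantly by such mergers, one pair at a time in random order. The volume fraction $\omega_d\varepsilon^d$ is conserved and is kept fixed.

**Theorem 2.5 (Coarsening of droplets).** *Let $d\ge3$, $0\le\gamma<2/d$ and $\kappa=\gamma+2/d$. There is $\varepsilon_0>0$ such that, for each $\varepsilon\in(0,\varepsilon_0]$, there is no gelation and*
$$\limsup_{n\to\infty}\big\langle m\notin[A^{-1}t^{1/\kappa},At^{1/\kappa}]\big\rangle_t\le CA^{-c},\qquad t,A\ge1.$$

The proof is in Section 7. The Stokes–Einstein case is $d=3$, $\gamma=1/3$. There the typical mass is of order $t$ and the typical radius is of order $t^{1/3}$.

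## 3. Background discussion

### 3.1. Comments on the main results

**Remark 3.1 (Plausibility of the threshold).** If most of the mass sits in particles of size $m$, they are $m^{1/d}$ apart and merge after a time of order $m^{-\lambda}m^{s/d}=m^\sigma$. These times are summable over dyadic $m$ exactly when $\sigma<0$. The difficulty is to exclude faster routes, in which large particles gather in small regions and merge there at very high rates. Lemma 4.2 does this. ◊

**Remark 3.2 (Why the gel is inert).** In Theorem 2.4 the gel produces a coagulation rate whose spatial average is the gel mass, as in Flory's equation. But the gel collects at very sparse points, so this rate is close to zero at almost all locations (Lemma 6.1). ◊

**Remark 3.3 (Large volume fraction).** Some restriction on $\varepsilon$ is necessary in Theorem 2.5. If $\omega_d\varepsilon^d>1$, the total volume of the balls exceeds $n^d$ with high probability. They can then be disjoint only if one has radius above $n/2$, so a macroscopic droplet exists at time zero. ◊

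**Remark 3.4 (What remains open).** We do not prove that $\langle\cdot\rangle_t$ converges as $n\to\infty$ at fixed range. As in [2], gelation is defined through an upper limit. We also leave open non-gelation under the centre-of-mass rule when $s\le d+1$, and Theorem 2.4 without positive definiteness. ◊

### 3.2. Literature survey

**Mean-field coagulation.** See [1] for a survey. Gelation for $\lambda>1$ was proved under various assumptions in [13, 8, 10]. These proofs bound the flux of mass through each size scale, and Proposition 4.4 is a spatial version of their idea.

Locations or types are included in [18, 22, 3, 2], and more recently in [15, 21]. These works concern mean-field scaling or its limiting equations. We know of no earlier gelation threshold for this process at fixed density.

**Flory and Stockmayer.** The two solutions go back to [9, 24]; see also [25]. Stockmayer's solution is known to arise when large particles are frozen or removed by an additional rule [11, 20]. No such rule is present in Theorem 2.4. The limit there is of the type introduced for equilibrium systems in [17].

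**Moving particles.** The Smoluchowski equation was derived from Brownian particles at vanishing volume fraction in [16, 12]. The $t^{1/3}$ law for droplets was predicted in [5, 23]. The growth of one droplet among fixed obstacles is studied in [19].

Our pairing argument in Section 7 follows the one for coalescing random walks in [6]. The idea of bounding coarsening by the cost of transport is due to Kohn and Otto [14], who obtained one-sided, time-averaged bounds for Cahn–Hilliard equations. The functional of Section 4.1 appears to be new.

### 3.3. Comparison to long-range percolation

In mean-field scaling, the product kernel gives the components of the Erdős–Rényi graph. At fixed density the analogous graph is long-range percolation, but it behaves differently from the coagulation process. For $d\ge2$ it percolates at large times even with short-range edges. On $\mathbb Z$ it can percolate at the borderline $s=2$; see [4].

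A coagulated particle is a point and has no boundary through which to grow. By Corollary 2.2, the threshold is then $s=2d$ in every dimension, and the borderline case does not gel.

## 4. Preparations

### 4.1. The transport inequality

Let $y_a$ be the initial position of atom $a$, and put $A_0=1+2^{d+1}\omega_d$. Let $\varrho_a$ be the least $\varrho\ge1$ such that, for every $r\ge\varrho$, the ball $B(y_a,r)$ initially contains at most $A_0r^d$ atoms.

If $\varrho_a>2^j$, then for some $i\ge j$ the ball $B(y_a,2^{i+1})$ contains more than $A_0 2^{id}$ atoms. The Mecke formula [7] and the Poisson tail bound therefore give
$$\mathbb E\sum_a\varrho_a^q\le C_qn^d,\qquad q>0.\tag{4.1}$$

Let $Y_a(t)\in\mathbb R^d$ be the total displacement of atom $a$, each jump being measured along a shortest segment. Fix $q>0$, and define
$$\ell_a=(\varrho_a^2+|Y_a|^2)^{1/2},\qquad D_i=\Big(\frac1{m_i}\sum_{a\in i}\ell_a^q\Big)^{1/q},$$
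where the sum runs over the atoms of particle $i$.

**Lemma 4.1 (Packing).** *At any time, for all $x$ and $r$, the particles with $|x_i-x|\le r$ and $D_i\le r$ have total mass at most $Cr^d$. In particular, $m_i\le CD_i^d$.*

*Proof.* Put $k=2^{1/q}$. By Markov's inequality, at least half of the atoms of each such particle satisfy $\ell_a\le kr$. These atoms started within distance $(1+k)r$ of $x$. If $a$ is one of them, all of them started in $B(y_a,2(1+k)r)$. Since $\varrho_a\le kr$, there are at most $A_0(2(1+k)r)^d$ of them. For the last claim take $x=x_i$ and $r=D_i$. ∎

For $\eta>0$ define
$$\Psi=\sum_im_i^{-\eta}\sum_{a\in i}\ell_a^q=\sum_im_i^{1-\eta}D_i^q .$$
Lemma 4.1 gives
$$\Psi\ge c\sum_im_i^{1+q/d-\eta}.\tag{4.2}$$

**Lemma 4.2 (Effect of one coagulation).** *Let $q>0$ under the lottery rule, and $q\ge1$ under the centre-of-mass rule. There is $\delta\in(0,1)$, depending only on $q$ and $\eta$, with the following property. If particles $i,j$ with $m_i\le m_j$ merge at distance $r$, then the change of $\Psi$, averaged over the placement, is at most*
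$$C\,m_i\,m_j^{-\eta}\,r^q\,\mathbf 1\{r>\delta(D_i\vee D_j)\}.$$

*Proof.* Put $m=m_i+m_j$ and $\theta=m_i/m$. Under the lottery rule the atoms of $j$ move by $r$ with probability $\theta$, and otherwise stay. Under the centre-of-mass rule they move by $\theta r$.

The quantity $\ell_a$ is $1$-Lipschitz in $Y_a$. Hence, using convexity in the second case, the mean of the new value of $\ell_a^q$ is at most
$$(1-\theta)\ell_a^q+\theta(\ell_a+r)^q\le(1+\eta\theta/2)\,\ell_a^q+C\theta r^q .$$
On the other hand,
$$m_j^{-\eta}=m^{-\eta}(1-\theta)^{-\eta}\ge m^{-\eta}(1+\eta\theta).$$
So the contribution of the atoms of $j$ to $\Psi$ changes in mean by at most $m^{-\eta}\theta m_j(Cr^q-\eta D_j^q/2)$. The same argument applies to $i$. The total is at most
$$\frac{m_im_j}{m^{1+\eta}}\Big(2Cr^q-\frac\eta2\,(D_i^q+D_j^q)\Big).$$
This is non-positive if $r\le\delta(D_i\vee D_j)$ with $\delta$ small, and it never exceeds $2Cm_im_j^{-\eta}r^q$. ∎

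**Proposition 4.3 (Transport inequality).** *Assume (1.1) and (1.3). For each $p\in(0,s/d-1)$,*
$$\langle m^p\rangle_t\le C+C\int_0^t\langle m^{p-\sigma}\rangle_u\,du .$$

*Proof.* Choose $q\in(pd,s-d)$, with $q\ge1$ under the centre-of-mass rule. This is possible by (1.3). Put $\eta=q/d-p$ and $r_{ij}=|x_i-x_j|$. By Lemma 4.2 and (1.1), the drift of $\Psi$ is at most
$$C\sum_jm_j^{\lambda-\eta}\sum_{i:\ r_{ij}>\delta(D_i\vee D_j)}m_i\,r_{ij}^{q-s}.$$

Split the inner sum into the shells $2^k\delta D_j<r_{ij}\le2^{k+1}\delta D_j$, $k\ge0$. The particles in shell $k$ have $r_{ij}\le2^{k+1}D_j$ and $D_i\le2^{k+1}D_j$. By Lemma 4.1 their total mass is at most $C(2^kD_j)^d$. Since $d+q-s<0$, the inner sum is at most
$$CD_j^{d+q-s}\le Cm_j^{1+(q-s)/d}.$$

The drift is therefore at most $C\sum_jm_j^{1+p-\sigma}$. Given the initial configuration, the process makes boundedly many jumps at bounded rates, so Dynkin's formula applies. Take expectations, and use (4.1) at time $0$ and (4.2) at time $t$. ∎

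### 4.2. The flux through a size scale

Say that a particle is in *class $j$* if its mass lies in $[2^j,2^{j+1})$. Put
$$g_j(t)=\langle2^j\le m<2^{j+1}\rangle_t,\qquad F_j=g_0+\dots+g_j,\qquad\beta=1+s/d .$$

**Proposition 4.4 (Flux inequality).** *Suppose that, for some $R\in[1,n]$,*
$$K\ge h(m\wedge m')^\lambda R^{-d}(1+|x-x'|/R)^{-s}.$$
*Then, with $C$ independent of $R$,*
$$\int_t^\infty\big(g_j(u)-2^{j+2}n^{-d}\big)_+^\beta\,du\le C\,2^{j\sigma}F_j(t).\tag{4.3}$$

*Proof.* A merger of two particles of class $j$ leaves the class, so each atom takes part in at most one such merger. The expected number of these mergers after time $t$ is therefore at most $n^d2^{-j}F_j(t)$.

Fix a time $u$ with $g_j(u)>2^{j+2}n^{-d}$. Let $y$ be the expected number of class $j$ particles per unit volume. Then $2n^{-d}\le2^{-j-1}g_j(u)\le y\le1$.

Put $b_0=\max(R,(2/y)^{1/d})\le n$, and tile the torus by cubes of side $b\in[b_0,2b_0]$. The number $N_Q$ of class $j$ particles in a cube $Q$ has mean $yb^d\ge2$. Hence $\mathbb E N_Q(N_Q-1)\ge(yb^d)^2/2$.

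Counting only pairs in a common cube, the expected rate of these mergers per unit volume is at least
$$c\,2^{j\lambda}y^2(b/R)^{d-s}\ \ge\ c\,2^{j\lambda}y^2\min\big(1,(yR^d)^{s/d-1}\big)\ \ge\ c\,2^{j\lambda}y^\beta .$$
Insert $y\ge2^{-j-1}g_j(u)$, integrate in time, and use $\beta-\lambda-1=\sigma$. ∎

If $\sigma<0$, Hölder's inequality and summation over the classes give, uniformly in $R$,
$$\int_0^T\langle L<m\le L'\rangle_u\,du\le C_T\big(L^{\sigma/\beta}+L'n^{-d}\big),\qquad1\le L\le L'.\tag{4.4}$$

We also use the following count:
$$\#\{\text{mergers of two particles of mass}>L\}\le\frac{\#\{\text{atoms}\}}L.\tag{4.5}$$
Indeed, each such merger lowers the number of particles of mass $>L$ by one. Each increase of that number uses more than $L$ atoms that were not in such a particle before.

### 4.3. Coagulation trajectories

A *trajectory* $\xi$ of size $k$ on $[0,t]$ consists of $k$ labelled initial positions and $k-1$ successive mergers, with their times and placements, that end in one particle.

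Let $\mathsf M_k$ be the following measure on trajectories. It is $1/k!$ times Lebesgue measure in the initial positions and the ordered times, and each merger is weighted by its rate and its placement law.

Let $V(\xi)$ be the time integral of the total coagulation rate inside $\xi$, and put
$$I(\xi,\Xi)=\int_0^t\sum_{(x,m)\in\xi_u}\ \sum_{(x',m')\in\Xi_u}K((x,m),(x',m'))\,du .$$
The next lemma is a form of the representation in [2, Section 4].

**Lemma 4.5 (Gibbs representation).** *We have*
$$\mathbb EZ_k(t)=\int\mathsf M_k(d\xi)\,e^{-V(\xi)}\,\mathbb Ee^{-I(\xi,\Xi)},\tag{4.6}$$
$$\mathbb E\big[Z_k(t)(Z_k(t)-1)\big]\le\mathbb E\Big[\Big(\int\mathsf M_k(d\xi)\,e^{-I(\xi,\Xi)}\Big)^2\Big].\tag{4.7}$$
*If $K\le mm'\psi(x-x')$ and $\int\psi\le H_0$, the total mass of $\mathsf M_k$ satisfies*
$$|\mathsf M_k|\le n^d\,\frac{k^{k-2}}{k!}\,(H_0t)^{k-1},\tag{4.8}$$
*with equality if both assumed bounds are equalities.*

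*Proof.* The density of the history of a finite system is the product of its merger rates and placement laws, multiplied by $\exp(-\int\text{total rate})$. Suppose that $k$ given atoms form one particle with trajectory $\xi$, and the others have history $\Xi$. The total rate splits into the rate inside $\xi$, the rate inside $\Xi$, and the cross rate.

Summing over the $k$ atoms with the multivariate Mecke formula [7] gives (4.6). The same computation for two trajectories gives (4.7), after dropping their internal and mutual damping factors.

For (4.8), fix the order in which the labels merge. By translation invariance, the position of each block is distributed according to a multiple of Lebesgue measure. Merging blocks of masses $m$ and $m'$ multiplies their two constants and contributes a factor of at most $H_0mm'$.

The sum of $\prod mm'$ over all merger sequences counts the spanning trees on $k$ labels with ordered edges, so it equals $(k-1)!\,k^{k-2}$. The ordered times contribute $t^{k-1}/(k-1)!$. ∎

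Under the lottery rule every particle sits at the initial position of one of its atoms. Let $\mu_a(t)$ be the mass at $y_a$.

**Lemma 4.6 (The lottery rule).** *Given the initial configuration, each $\mu_a$ is a non-negative martingale with $\mu_a(0)=1$. If $K\le mm'\psi(x-x')$ and $\int\psi\le H_0$, then*
$$\langle m\rangle_t\le(1-H_0t)^{-1},\qquad t<1/H_0 .$$

*Proof.* In a merger with the particle at $y_b$, the value $\mu_a$ becomes $\mu_a+\mu_b$ with probability $\mu_a/(\mu_a+\mu_b)$, and $0$ otherwise. Its mean is unchanged, and the mean of $\mu_a^2$ increases by $\mu_a\mu_b$.

For a set $S$ of atoms, let $e_S(t)$ be the conditional expectation of $\prod_{a\in S}\mu_a(t)^2$. A merger inside $S$ makes this product vanish. Hence
$$e_S'\le\sum_{a\in S}\sum_{b\notin S}\psi(y_a-y_b)\,e_{S\cup\{b\}},\qquad e_S(0)=1 .$$
The iteration of this inequality terminates, because there are finitely many atoms. It gives
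$$\sum_ae_{\{a\}}(t)\le\sum_{k\ge0}\frac{t^k}{k!}\sum_{a_0,\dots,a_k\text{ distinct}}\ \prod_{i=1}^k\sum_{j<i}\psi(y_{a_j}-y_{a_i}).$$
By the Mecke formula, the sum over $a_0,\dots,a_k$ has expectation at most $n^dk!\,H_0^k$. ∎

## 5. Proof of Theorems 2.1 and 2.3: threshold and coarsening

### 5.1. Non-gelation

*Proof of Theorem 2.1(1).* Here $\sigma\ge0$, so $m^{p-\sigma}\le m^p$. For fixed $n$ the moments $\langle m^p\rangle_t$ are bounded in $t$. Proposition 4.3 and Gronwall's lemma give $\langle m^p\rangle_t\le Ce^{Ct}$. By Markov's inequality, $\mathrm{NG}_t=1$. ∎

*Proof of Theorem 2.1(3).* By (4.6) and (4.8),
$$\langle m>L\rangle_t\le\sum_{k>L}\frac{k^{k-1}}{k!}(H_0t)^{k-1}.$$
If $eH_0t<1$, this tends to zero as $L\to\infty$, uniformly in $n$. The bound for the lottery rule follows from Lemma 4.6. ∎

### 5.2. Gelation and the giant particle

*Proof of Theorem 2.1(2).* The function $F_J$ is non-increasing. Minkowski's inequality in $L^\beta(t,2t)$ and (4.3) with $R=1$ give
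$$F_J(2t)\le C\Big(\frac{F_J(t)}t\Big)^{1/\beta}\sum_{j\le J}2^{j\sigma/\beta}+C\,2^Jn^{-d}.\tag{5.1}$$
For $\sigma<0$ the sum is bounded in $J$. Letting $n\to\infty$ and then $J\to\infty$, we get
$$\mathrm{NG}_{2t}\le C(\mathrm{NG}_t/t)^{1/\beta}.$$
Thus $v(t)=t^{d/s}\mathrm{NG}_t$ satisfies $v(2t)\le Cv(t)^{1/\beta}$, and $v\le1$ on $(0,1]$. Since $\beta>1$, the function $v$ is bounded. This proves the decay estimate and $T_{\rm gel}<\infty$.

For (2.1), fix $\zeta>0$. Two particles of mass $>\zeta n^d$ merge at rate at least $c_\zeta n^{\lambda d-s}$. By (4.5), the expected number of such mergers is at most $1/\zeta$. So the expected total time during which two such particles coexist tends to zero. Since $n^{-d}\#\{\text{atoms}\}$ is bounded in $L^2$, these times contribute $o(1)$ to the integral in (2.1).

At all other times, $G^L_t$ is at most the mass in particles with masses in $(L,\zeta n^d]$. By (4.4), its contribution is at most $C_T(L^{\sigma/\beta}+\zeta)$. Letting $\zeta\to0$ and $L\to\infty$ proves (2.1).

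Finally, $M_t$ is non-decreasing. For $t'<t$ this gives
$$1-\langle m\le L\rangle_{t'}-\frac1{t-t'}\int_{t'}^tn^{-d}\mathbb EG_u^L\,du\ \le\ n^{-d}\mathbb EM_t\ \le\ 1-\langle m\le L\rangle_t+Ln^{-d}.$$
Take the lower limit in $n$, then let $L\to\infty$ and $t'\uparrow t$. ∎

### 5.3. Coarsening

*Proof of Theorem 2.3.* Since $\lambda>1$, we have $0<\sigma<s/d-1$. Proposition 4.3 with $p=\sigma$ gives $\langle m^\sigma\rangle_t\le C(1+t)$. Hence $\langle m>At^{1/\sigma}\rangle_t\le CA^{-\sigma}$ for $t\ge1$.

Inequality (5.1) holds for either sign of $\sigma$. Using $F_J\le1$ and $\sigma>0$, it gives
$$\limsup_n\langle m\le L\rangle_t\le C(L^\sigma/t)^{1/\beta}.$$
Take $L=t^{1/\sigma}/A$. ∎

## 6. Proof of Theorem 2.4: the Kac limit

Throughout this section $K$ is given by (2.2) and the lottery rule is used. Note that $\int_{\mathbb T_n}\varphi_R=1$ and $\varphi_R\le CR^{-d}$.

### 6.1. The influence of the large particles

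**Lemma 6.1 (Large particles are not felt).** *Fix $T$. If $R$, $n/R$ and $L$ tend to infinity, then*
$$\Gamma(x)=\int_0^T\sum_{i:\,m_i(u)>L}m_i(u)\,\varphi_R(x-x_i(u))\,du$$
*tends to zero in probability. The law of $\Gamma(x)$ does not depend on $x$.*

*Proof.* The last claim is translation invariance. Fix $A,Q>1$ and consider three kinds of particles.

*Distant particles.* Those farther than $AR$ from $x$ contribute at most $T\int_{|y|>A}\varphi(y)\,dy$ in mean.

*Near and very large particles.* By Lemma 4.6 and Doob's inequality, a given initial position ever carries mass $>QR^d$ with probability at most $1/(QR^d)$. So such a particle appears within distance $AR$ of $x$ with probability at most $\omega_dA^d/Q$.

*Intermediate particles.* Those with mass in $(L,QR^d]$ contribute $\int_0^T\vartheta(u)\,du$ in mean, where
$$\vartheta(u)=\langle L<m\le QR^d\rangle_u\le1 .$$
Fix $B>1$ and tile the torus by cubes of side $b\in[BR,2BR]$. This is possible once $n/R\ge B$. For two points in a common cube, $\varphi_R\ge c_BR^{-d}$ with $c_B>0$.

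If $S$ is the intermediate mass in a cube, these particles merge with each other at total rate at least $\frac12c_BR^{-d}(S^2-QR^dS)$. Since $\mathbb ES=b^d\vartheta$, the expected rate per unit volume is at least $\frac12c_B(B^d\vartheta^2-Q)$. By (4.5),
$$B^d\int_0^T\vartheta^2\le QT+\frac2{c_BL}.$$
As $B$ is arbitrary, $\int_0^T\vartheta\to0$ for each fixed $Q$.

Now let $Q\to\infty$ and then $A\to\infty$. ∎

### 6.2. Two inequalities for the limit points

Take any sequence with $R\to\infty$ and $n/R\to\infty$. Each function $\langle m\le L\rangle_t$ is monotone in $t$. By Helly's theorem, we may pass to a subsequence along which
$$n^{-d}\mathbb EZ_k(t)\to a_k(t)\qquad\text{for all }k\text{ and }t .$$
Put
$$\rho(t)=\sum_kka_k(t)\le1,\qquad U(t)=\int_0^t\rho(u)\,du .$$
The function $\rho$ is non-increasing. Let $L\to\infty$ along the subsequence so slowly that $L/R^d\to0$ and $\rho_L(t):=\langle m\le L\rangle_t$ converges to $\rho$ in $L^1_{\rm loc}$.

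**Lemma 6.2.** *For all $k$ and $t$,*
$$a_k(t)\ge\frac{k^{k-2}}{k!}\,t^{k-1}e^{-kU(t)},\tag{6.1}$$
$$\sum_ka_k(t)\le1-\frac12\int_0^t\rho(u)^2\,du .\tag{6.2}$$

*Proof.* In (4.6) we have $V\le Ck^2tR^{-d}\to0$, and (4.8) is an equality with $H_0=1$. Write $I(\xi,\Xi)=X+X'$, where $X$ comes from the particles of $\Xi$ of mass $\le L$. Translation invariance gives, for every $\xi$,
$$\mathbb EX=k\int_0^t\rho_L\to kU(t).$$

The particles of $\xi$ only occupy its $k$ initial positions $y_1,\dots,y_k$. So $X'\le k\sum_a\Gamma(y_a)$, with $T=t$ in Lemma 6.1. That lemma gives $\mathbb E[X'\wedge1]\to0$ uniformly in $\xi$. By Jensen's inequality,
$$\mathbb Ee^{-I}\ge e^{-\mathbb EX}-\mathbb E[X'\wedge1],$$
which proves (6.1).

The Fourier coefficients of $\varphi_R$ are non-negative, and the zeroth one is $n^{-d}$. Summing over the particles of mass $\le L$, we therefore have
$$\sum_{i\ne j}m_im_j\,\varphi_R(x_i-x_j)\ge n^{-d}\Big(\sum_im_i\Big)^2-CLR^{-d}\sum_im_i .$$
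So the expected coagulation rate per unit volume is at least $\frac12\rho_L^2-CLR^{-d}$. Each coagulation removes one particle, and the initial density is one. Fatou's lemma gives (6.2). ∎

### 6.3. Identification of the limit

*Proof of Theorem 2.4(1).* We use the classical identities
$$\sum_k\frac{k^{k-1}}{k!}(we^{-w})^k=w,\qquad\sum_k\frac{k^{k-2}}{k!}(we^{-w})^k=w-\frac{w^2}2,\qquad0\le w\le1 .$$
Both power series have radius of convergence $1/e$.

*Step 1: a lower bound on $U$.* Since $\sum_ka_k(t)<\infty$, (6.1) forces $te^{-U(t)}\le1/e$. That is,
$$U(t)\ge1+\log t,\qquad t>0.\tag{6.3}$$
As $\rho\le1$, the case $t=1$ shows that $U(t)=t$ on $[0,1]$.

*Step 2: equality for $t>1$.* Put $f(x)=x-\log x$. By (6.3), the equation $f(x)=U(t)-\log t$ has solutions $w\le1\le W$. Since $U(t)\le t$, we have $W\le t$. Put $\tau=t/W\in[1,t]$, so that $U(t)=W+\log\tau$.

Let $\chi(u)$ equal $1$ on $[0,1]$, $1/u$ on $[1,\tau]$, and $1/\tau$ on $[\tau,t]$. Integration by parts and (6.3) give
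$$\int_0^t\rho\chi=\frac{U(t)}\tau+\int_1^\tau\frac{U(u)}{u^2}\,du\ \ge\ 2+\frac{W-2}\tau=\int_0^t\chi^2 .$$
Hence
$$\int_0^t\rho^2\ge2\int_0^t\rho\chi-\int_0^t\chi^2\ge2+\frac{W(W-2)}t .$$
Since $te^{-U(t)}=we^{-w}$, inequalities (6.1) and (6.2) now give
$$\frac{w-w^2/2}t\le\sum_ka_k(t)\le\frac{W-W^2/2}t .$$
This means that $W-1\le1-w$.

On the other hand, $f(1-x)>f(1+x)$ for $0<x<1$. So $w<1$ would imply $W-1>1-w$. Therefore $w=W=1$ and $U(t)=1+\log t$.

*Step 3: the means.* By monotonicity, $\rho(t)=\min(1,1/t)$ for all $t$. Now (6.1) reads $a_k(t)\ge c_k(t)$, while $\sum_kka_k(t)=\sum_kkc_k(t)$. Thus $a_k(t)=c_k(t)$ for all $k$.

*Step 4: concentration.* Let $t>0$ and $z=kU(t)$. Sample $\xi$ from $\mathsf M_k/|\mathsf M_k|$, independently of $\Xi$. Step 3 and (4.6) show that $\mathbb Ee^{-I}\to e^{-z}$. Also $X'\to0$ in probability and $\mathbb EX\to z$. Consequently,
$$\mathbb E\big[e^{-X}-e^{-z}+e^{-z}(X-z)\big]\to0 .$$
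By strict convexity, $X\to z$ in probability, so $e^{-I}\to e^{-z}$ in $L^2$. Then (4.7) gives
$$\limsup\mathbb E\big[(n^{-d}Z_k(t))^2\big]\le c_k(t)^2 .$$
Together with Step 3, this proves $L^2$ convergence along the subsequence. The limit does not depend on the subsequence. The case $t=0$ is the Poisson law of large numbers. ∎

*Proof of Theorem 2.4(2).* For fixed $R$, the kernel (2.2) satisfies (1.1) with $\lambda=2$. So Theorem 2.1(1) covers $s\ge2d$, and Theorem 2.1(3) gives $T^R_{\rm gel}\ge1$.

Let $s<2d$. Part (1) of the present theorem yields
$$\liminf_{R\to\infty}\mathrm{NG}^R_t\ge\sum_kkc_k(t)=\min(1,1/t).$$
For $t'<t$ and $L\le L'$, monotonicity and (4.4) give
$$\langle m\le L'\rangle_t\le\langle m\le L\rangle_{t'}+\frac{C_t}{t-t'}\big(L^{\sigma/\beta}+L'n^{-d}\big),$$
with $C_t$ independent of $R$. Let $n$, $L'$, $R$ and $L$ tend to infinity in this order, and then let $t'\uparrow t$. This gives $\limsup_R\mathrm{NG}^R_t\le\min(1,1/t)$. In particular, $T^R_{\rm gel}\to1$. ∎

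## 7. Proof of Theorem 2.5: Brownian droplets

In this section constants may depend on $\varepsilon\le1$, except those in Lemmas 4.1 and 4.2.

### 7.1. The masses grow at least at the predicted rate

We show that
$$\limsup_{n\to\infty}\langle m\le L\rangle_t\le C(L^\kappa/t)^{1/2}.\tag{7.1}$$

Fix $\mu=(9/8)^j$ and consider the class of masses in $[\mu,9\mu/8)$. Put
$$g(u)=\langle\mu\le m<9\mu/8\rangle_u,\qquad F(u)=\langle m<9\mu/8\rangle_u,\qquad r=\varepsilon\mu^{1/d}.$$

Let $4\mu n^{-d}\le z\le1$ and suppose that $g(u)\ge z$. Tile the torus by cubes of side $b\in[b_0,2b_0]$, where $b_0=(4\mu/z)^{1/d}$. In each cube, group the droplets of the class into disjoint pairs, leaving at most one unpaired. The expected number of pairs per unit volume is at least
$$\frac12\Big(\frac z{2\mu}-\frac z{4\mu}\Big)=\frac z{8\mu}.$$

Follow one pair until either droplet leaves the class. Before that time, each droplet absorbs total mass less than $\mu/8$, from distances at most $4r$. These mergers shift its centre by at most $r/2$ in total. The difference of the two centres is therefore within $r$ of its Brownian part.

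That Brownian part is a time-changed standard Brownian motion in $\mathbb R^d$, whose clock runs at rate at least $\mu^{-\gamma}$. It starts within distance $\sqrt d\,b$ of the origin. Since $d\ge3$ and $r\le b$, such a Brownian motion enters $B(0,r)$ before time $b^2$ with probability at least $c(r/b)^{d-2}$.

If it does so while both droplets are still in the class, their distance is at most $2r$, and they cannot be disjoint. Hence, with probability at least $cz^{1-2/d}$, one of them leaves the class within time
$$\Delta=b^2\mu^\gamma\le C\mu^\kappa z^{-2/d}.$$
It follows that $F(u)-F(u+\Delta)\ge cz^{2-2/d}$ whenever $g(u)\ge z$.

The function $F$ is non-increasing with values in $[0,1]$, so $\int_0^\infty(F(u)-F(u+\Delta))\,du\le\Delta$. Thus the set $\{u:g(u)\ge z\}$ has Lebesgue measure at most $C\mu^\kappa z^{-2}$. Integrating over $z$ gives
$$\int_0^tg(u)\,du\le C(t\mu^\kappa)^{1/2}+4\mu tn^{-d}.$$
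Sum over the classes with $\mu\le L$, and use monotonicity in time. This proves (7.1), and with it the lower half of the estimate in Theorem 2.5.

### 7.2. The masses grow at most at the predicted rate

Take $q=2$ in Section 4.1, and let $Y_a$ include the Brownian displacements. Since $\gamma<2/d$, we can choose $\eta>0$ with $\eta+\gamma<\kappa/2$. Put $p=2/d-\eta>0$.

By Lemma 4.1, every merger takes place at distance at most
$$\varepsilon(m_i^{1/d}+m_j^{1/d})\le C\varepsilon(D_i\vee D_j).$$
Choose $\varepsilon_0\le1$ with $C\varepsilon_0\le\delta$. By Lemma 4.2, no merger then increases $\Psi$. This includes the mergers at time zero and those in instantaneous cascades.

Between mergers, Itô's formula gives $\Psi$ the drift $2d\sum_im_i^{1-\eta-\gamma}$. Localisation, Fatou's lemma, (4.1) and (4.2) yield
$$\langle m^p\rangle_t\le C+C\int_0^t\langle m^{-\eta-\gamma}\rangle_u\,du .$$
Since $\eta+\gamma<\kappa/2$, integration of (7.1) gives
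$$\limsup_n\langle m^{-\eta-\gamma}\rangle_u\le Cu^{-(\eta+\gamma)/\kappa}.$$
The integrand above is bounded by one, and $1-(\eta+\gamma)/\kappa=p/\kappa$. Therefore
$$\limsup_{n\to\infty}\langle m^p\rangle_t\le C(1+t)^{p/\kappa}.$$
Markov's inequality shows that $\mathrm{NG}_t=1$ for all $t$, and it gives the upper half of the estimate in Theorem 2.5. ∎
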